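\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=2.7cm, bottom=2.7cm, left=2.7cm, right=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bH{\mathbb H}
\newcommand\CR{\mathcal R}
\newcommand\CK{\mathcal K}
\newcommand\CH{\mathcal H}
\newcommand\fd{\mathfrak d}
\newcommand\fa{\mathfrak a}
\newcommand\bw{\mathbf w}
\newcommand\one{\mathbf 1}
\newcommand\el{\mathsf{ell}}
\newcommand\st{\mathsf{st}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Tr{\operatorname{Trans}}
\newcommand\pr{\operatorname{pr}}
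\newcommand\Nm{\operatorname{Nm}}
\newcommand\Cusp{\operatorname{Cusp}}
\newcommand\Spin{\mathsf{Spin}}
\DeclareMathOperator*{\Av}{Av}
\def\<{\langle}
\def\>{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Endoscopic identities for unipotent representations]{Endoscopic character identities for unipotent representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endoscopic character identities for all tempered unipotent $L$-packets of a split $p$-adic group with connected centre and of its pure inner twists. This covers every split adjoint group, with no condition on $p$. The identities single out one normalisation of Lusztig's correspondence, in which the enhancement of a supercuspidal representation is read off from its Frobenius eigenvalue. The main tool is a formula for Shintani descent, whose specialisation in degree zero is the flip that defines the elliptic nonabelian Fourier transform.
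\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\bF_q$. Let $G$ be a split connected reductive $F$-group with connected centre, for example an adjoint group. Semisimple elements of the complex dual group $G^\vee$ then have connected centralisers. The pure inner twists $G_\beta$ of $G=G_1$ are indexed by the characters $\beta$ of $\pi_0(Z(G^\vee))$. For adjoint $G$ these are all the inner twists. An irreducible smooth representation of $G_\beta(F)$ is \emph{unipotent} if its restriction to some parahoric subgroup contains a unipotent representation of the finite reductive quotient.

For $x\in G^\vee$, with Jordan decomposition $x=su$, put $A_x=\pi_0(Z_{G^\vee}(x))$, and call $x$ \emph{tempered} if $s$ lies in a compact subgroup. Kazhdan and Lusztig \cite{KL} and Lusztig \cite{L4} constructed a bijection
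\begin{equation}\label{e:LLC}
G^\vee\backslash\{(x,\rho)\mid x\text{ tempered},\ \rho\in\widehat A_x\}\longrightarrow\bigsqcup_\beta\,\{\text{irreducible tempered unipotent representations of }G_\beta(F)\},
\end{equation}
written $(x,\rho)\mapsto\pi(x,\rho)$, in which $\beta$ is the character of $Z(G^\vee)$ on $\rho$. The construction starts from a labelling of the supercuspidal unipotent representations of Levi subgroups, which is found case by case and is not unique \cite{FOS}. It extends this labelling by means of Hecke algebras; see \cite{AO} for a formulation in terms of Jacquet modules.

Let $\Gamma_u$ be the reductive part of $Z_{G^\vee}(u)$. For commuting semisimple $s,h\in\Gamma_u$, with $su$ tempered, put
\begin{equation}
\Pi(u,s,h)=\sum_{\rho\in\widehat A_{su}}\tr\rho(h)\,\pi(su,\rho).
\end{equation}
The split group $H$ dual to $Z_{G^\vee}(h)$ is an endoscopic group of every $G_\beta$. Stable virtual representations $S$ of $H(F)$ have a transfer $\Tr_hS$ to these groups. We use the Whittaker normalisation and include the Kottwitz signs, see section \ref{s:transfer}. The centre of $H$ need not be connected, so we make the following definition.

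\begin{definition}\label{d:S}
Let $H$ be any split connected reductive group, $\pr:H\to H_{\ad}$ its adjoint quotient, and $\pr^\vee$ the dual map. Write a tempered $x\in H^\vee$ as $z\pr^\vee(x')$ with $z$ central, and let $\chi_z$ be the character of $H(F)$ attached to $z$. Put
\[
S_H(x)=\chi_z\otimes\pr^*\Big(\sum_\rho\dim\rho\cdot\pi(x',\rho)\Big),
\]
the sum being over those $\rho\in\widehat A_{x'}$ which belong to the split form of $H_{\ad}$.
\end{definition}

For unipotent representations, the refined local Langlands conjecture reads as follows.

\begin{conjecture}\label{conj}
The bijections \eqref{e:LLC} can be normalised so that:
\begin{enumerate}
\item $S_H(x)$ depends only on $x$ and is stable, for every split $H$;
\item $\Tr_h S_H(su)=\Pi(u,s,h)$ for all $G$ and all $(u,s,h)$, where $H^\vee=Z_{G^\vee}(h)$.
\end{enumerate}
\end{conjecture}

For $\mathsf{SO}(2n+1)$ and large $p$, part (1) is due to M\oe glin and Waldspurger \cite{MW1} and part (2) to Waldspurger \cite{W2}. Their proofs rest on the fact that parahoric restriction turns the flip $(s,h)\mapsto(h,s)$ into Lusztig's nonabelian Fourier transform. Ciubotaru \cite{Ci} verified this fact at the hyperspecial parahoric of the exceptional groups, and Aubert, Ciubotaru and Romano \cite{ACR} conjectured it in general as a step towards Conjecture \ref{conj}. Global methods give packets with endoscopic identities for classical and similitude groups \cite{Ar3,Xu}, and Takanashi \cite{Ta} has recently proved the identities for the Gan--Savin packets of $G_2$. The results on stability and endoscopy for general groups in \cite{Ka,Fu,KV} concern packets whose members are all supercuspidal, whereas a unipotent packet always has an Iwahori-spherical member. In \cite{CO}, part (1) is kept as a hypothesis.

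Our main result is:

\begin{theorem}\label{t:main}
Conjecture \ref{conj} holds for every $F$. More precisely, there is a unique family of bijections \eqref{e:LLC}, one for each split group with connected centre, which satisfies (1) and (2) and for which $\pi(x,\one)$ is the representation of Kazhdan and Lusztig. It matches cuspidal pairs with supercuspidal representations, and it is obtained from this labelling of the supercuspidal representations by Lusztig's construction.
\end{theorem}

The last sentence is made precise in Theorem \ref{t:precise}, and Remark \ref{r:compare} compares our labelling with those in the literature. The identities also hold for nontempered $x$, with standard modules in place of the $\pi(x,\rho)$.

The normalisation forced by endoscopy has a simple description. The element $s$ is central in $A_{su}$, so it acts on $\rho$ by a scalar $\omega_\rho$. On the other side, a supercuspidal unipotent representation $\tau$ has a Frobenius eigenvalue $\omega_\tau$ of absolute value one, coming from the cohomology of Deligne--Lusztig varieties (Lemma \ref{l:phase}).

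\begin{theorem}\label{t:frob}
Let $G$ be simple and adjoint. If $\tau=\pi(x,\rho)$ is supercuspidal, then $\omega_\tau=\omega_\rho$. Given $x$ and $\beta$, this equality determines $\rho$.
\end{theorem}

In the proof we use the identity (2) as a definition. By induction it produces virtual representations $\pi(x,\rho)$. Their Jacquet modules are given by a fixed point formula in $G^\vee$, and their elliptic norms by Arthur's orthogonality relations. These two invariants identify $\pi(x,\rho)$ when $(x,\rho)$ is not cuspidal (sections \ref{s:virtual} and \ref{s:noncusp}). M\oe glin uses them in a similar way for classical groups \cite{Mo}, and the fixed point formula is in the spirit of \cite{ABV}.

For a cuspidal pair, the same invariants only give a unit vector whose Jacquet modules vanish, and it is not even clear that its constituents are unipotent. The main new step is Theorem \ref{t:shintani}: on Iwahori-fixed vectors, Shintani descent of degree $n$ acts on the parameters by
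\[
(s,h)\longmapsto(s^nh,s).
\]
We obtain this from twisted endoscopy for unramified base change, using a matching of conjugacy classes that goes back to Kottwitz \cite{Ko1} and its relation with Deligne--Lusztig varieties \cite{L1,DM}. The value $n=0$ gives the flip, and the dependence on $n$ separates the representations by their Frobenius eigenvalues. Different $x$ are separated by the Hecke operators of Fargues and Scholze, an idea taken from \cite{Fu,KV}. The only case analysis that we need to carry out is Lemma \ref{l:list}.

We do not treat groups that are not inner to a split group, and for split groups with disconnected centre we prove only (1). We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\bC$ throughout.

\section{Parameters and cuspidal data}

\subsection{Parameters}
Let $H$ be a split connected reductive group with a split Borel pair $T\subset B$, and let $\varpi$ be a uniformiser. An element $t\in T^\vee$ gives the unramified character $\chi_t:\mu(\varpi)\mapsto\mu(t)$ of $T(F)$. If $t$ is central, $\chi_t$ extends through the Kottwitz homomorphism to $H(F)$ and its inner twists.

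A \emph{parameter} is a pair $\varphi=(\lambda,N)$, with $\lambda\in H^\vee$ semisimple, $N\in\operatorname{Lie}H^\vee$ and $\Ad(\lambda)N=q^{-1}N$. Given $x=su$, choose an $\mathfrak{sl}_2$-triple through $N=\log u$ that is centralised by $s$. Let $\psi$ be its cocharacter and $\Gamma_u$ its centraliser, and put $\lambda=s\,\psi(q^{-1/2})$. This matches conjugacy classes of elements $x$ and of parameters $\varphi$, and identifies $A_x$ with the component group $A_\varphi$ of the centraliser $Z(\varphi)$. We use both notations.

The parameter is \emph{discrete} if $Z(\varphi)$ contains no noncentral torus. If $H$ is semisimple, there are finitely many classes of discrete parameters. Each is tempered, is determined by the class of $\lambda$, and has $A_\varphi=Z_{\Gamma_u}(s)$. As in \cite{Ci}, a pair $(s,h)$ of commuting semisimple elements of $\Gamma_u$ is \emph{elliptic} if $Z_{\Gamma_u}(s,h)$ is finite. Equivalently, $h$ is \emph{isolated} (its centraliser is semisimple) and $\varphi$ is discrete in the centraliser of $h$.

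Let $P$ be a standard parabolic subgroup with Levi subgroup $M$. Let $X_M(\varphi)$ be the variety of conjugates $Q$ of $P^\vee$ with $\lambda\in Q$ and $N\in\operatorname{Lie}Q$. A subscript $Q$ denotes the image in the Levi quotient of $Q$, which is $M^\vee$ up to inner automorphisms. Integrals over such varieties are taken with respect to the Euler characteristic.

\subsection{Restriction}
The letter $G$ is reserved for split groups with connected centre. Their Levi subgroups are again of this kind. Let $\CK(G)$ be the vector space with basis the classes $[\varphi,\rho]$, $\rho\in\widehat A_\varphi$. For semisimple $h\in Z(\varphi)$ put $\{\varphi,h\}=\sum_\rho\tr\rho(h)[\varphi,\rho]$, and define
\begin{equation}\label{e:r}
r_M\{\varphi,h\}=\int_{Q\in X_M(\varphi)^h}\{\varphi_Q,h_Q\}\in\CK(M).
\end{equation}
We use the following standard fact. If $D$ is a maximal torus of $Z(\varphi,h)^0$, then every semisimple element in the component $hZ(\varphi)^0$ is conjugate to $th$ for some $t\in D$.

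\begin{lemma}
Formula \eqref{e:r} defines a linear map $r_M:\CK(G)\to\CK(M)$, and these maps are transitive.
\end{lemma}

\begin{proof}
The integrand is $D$-invariant, so we may integrate over the $D$-fixed points. There $h$ and $th$ have the same fixed points, and $h_Q$ and $(th)_Q$ lie in the same component of $Z(\varphi_Q)$. Hence the integral depends only on the class of $h$ in $A_\varphi$. Transitivity is Fubini's theorem.
\end{proof}

\subsection{Graded Hecke algebras}
A pair $(\varphi,\rho)$ is \emph{cuspidal} if $\varphi$ is discrete and $(u,\rho)$ is a cuspidal pair of $Z_{G^\vee}(s)$ in the sense of \cite{L2}. A \emph{cuspidal datum} $\fd=(L,\varphi_L,\rho_L)$ consists of a standard Levi subgroup and a tempered cuspidal pair for it. For $\nu\in\fa_L=X_*(Z(L^\vee))\otimes\mathbb R$, put $\fd_\nu=[(e^\nu\lambda_L,N_L),\rho_L]$. For $v\in\CK(G)$, let $m_\fd(v,\nu)$ be the coefficient of $\fd_\nu$ in $r_Lv$.

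Put $C=Z_{G^\vee}(s_L)$, with Lie algebra $\mathfrak c$. By \cite[9.2]{L2}, the group $W_\fd=N_C(C\cap L^\vee)/(C\cap L^\vee)$ fixes the cuspidal pair and is generated by the reflections $s_\alpha$ in the indivisible roots $\alpha$ of $Z(L^\vee)^0$ in $\mathfrak c$. It is therefore the stabiliser of $[\varphi_L,\rho_L]$ in $N_{G^\vee}(L^\vee)/L^\vee$. Let $c_\alpha-1$ be the size of the largest Jordan block of $\ad N_L$ on $\mathfrak c_\alpha\oplus\mathfrak c_{2\alpha}$, and put
\begin{equation}\label{e:k}
k_\alpha=\tfrac12c_\alpha\log q>0.
\end{equation}
The graded Hecke algebra $\bH_\fd$ is generated by $W_\fd$ and the polynomial functions $f$ on $\fa_L$, subject to $fs_\alpha-s_\alpha\,{}^{s_\alpha}\!f=k_\alpha(f-{}^{s_\alpha}\!f)/\alpha$ for the simple roots $\alpha$. All its modules will be finite dimensional with real weights.

\begin{theorem}[Lusztig \cite{L3}, see also \cite{AMS}]\label{t:lusztig}
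Every pair $(\varphi,\rho)$ belongs to one conjugacy class of cuspidal data, and $(\varphi,\one)$ belongs to a datum with $L=T$. The pairs that belong to $\fd$ index standard $\bH_\fd$-modules $E(\varphi,\rho)$ with the following properties.
\begin{enumerate}
\item[(a)] They form a basis of the Grothendieck group, and they are irreducible for tempered $\varphi$.
\item[(b)] The generalised $\nu$-weight space of $E(\varphi,\rho)$ has dimension $m_\fd([\varphi,\rho],\nu)$. This number is zero for pairs that do not belong to $\fd$.
\end{enumerate}
\end{theorem}

We explain how to read (b) from \cite{L3}. Let $X(\nu)\subset X_L(\varphi)$ be the locus where $\varphi_Q$ is conjugate to $(e^\nu\lambda_L,N_L)$. It carries the local system defined by $\rho_L$. If it is nonempty, we may assume that the compact part of $\lambda$ is $s_L$, and then $X(\nu)$ lies in the flag variety $C\cdot P^\vee$ of $C$. The module $E(\varphi,\rho)$ is the multiplicity space of $\rho$ in the homology of $\bigsqcup_\nu X(\nu)$ with these coefficients, and the pair belongs to $\fd$ when this space is nonzero. The homology lies in even degrees, and $X(\nu)$ contributes the weight $\nu$. The trace of an element $h$ of finite order on the homology of $X(\nu)$ is $\int_{X(\nu)^h}\tr\rho_L(h_Q)=m_\fd(\{\varphi,h\},\nu)$, which gives (b).

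Pairs that belong to a datum with $L=T$ are called \emph{principal}. We need two more facts.

\begin{theorem}\label{t:weights}
\textup{(a) (\cite{EM,BC})} A virtual $\bH_\fd$-module is determined by its weight multiplicities.

\textup{(b) (\cite{Re,W1}, see also \cite{ACR})} Let $G$ be adjoint and $\varphi$ tempered. Let $A_\varphi$ act as usual on a Cartan subalgebra $\mathfrak t$ of $Z_{\Gamma_u}(s)$. The Euler--Poincar\'e pairing of $E(\varphi,\rho)$ with itself is
\[
(\rho,\rho)_\el=|A_\varphi|^{-1}\sum_{h\in A_\varphi}|\tr\rho(h)|^2\,{\det}_{\mathfrak t}(1-h).
\]
\end{theorem}

Let $\CK(G)_\fd$ be the span of the pairs that belong to $\fd$. By (a), the component of $v$ in $\CK(G)_\fd$ vanishes if and only if $m_\fd(v,\cdot)=0$. With transitivity this gives
\begin{equation}\label{e:support}
r_M\,\CK(G)_\fd\subset\sum_{\fd'}\CK(M)_{\fd'},\qquad \fd'\text{ conjugate to }\fd\text{ under }G^\vee.
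\end{equation}
In particular, the proper restrictions of a cuspidal pair vanish.

\subsection{The scalars $\omega_\rho$}
Let $G$ be simple and adjoint, and fix $u$ and $\beta$. For semisimple $s\in\Gamma_u$, let $\Cusp(s)$ be the set of $\rho\in\widehat A_{su}$ such that $(su,\rho)$ is cuspidal and $Z(G^\vee)$ acts on $\rho$ by $\beta$. Call $s$ \emph{multiple} if $|\Cusp(s)|\ge2$.

\begin{lemma}\label{l:list}
\textup{(a)} The scalars $\omega_\rho$, $\rho\in\Cusp(s)$, are distinct.

\textup{(b)} Let $s,s'$ be multiple and not conjugate in $\Gamma_u$. Suppose $\omega_\rho=\omega_{\rho'}$ for some $\rho\in\Cusp(s)$ and $\rho'\in\Cusp(s')$. Then $G^\vee$ is a spin group, $\beta(-1)=-1$, and $s,s'$ represent all the multiple classes. Moreover there are positive integers $k\ne k'$ such that, in the vector representation, $u$ has Jordan type $(2k-1,2k-5,\dots)$ on the fixed space of $s$, and $(2k'-1,2k'-5,\dots)$ on that of $s'$.
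\end{lemma}

\begin{proof}
We use the classification of cuspidal pairs in \cite{L2}. A connected group has at most one cuspidal pair with a given central character. For isolated $s$, the centre of $Z_{G^\vee}(s)$ is generated by $s$ and $Z(G^\vee)$. This proves (a), and shows that a multiple $s$ is not central. So there is no multiple $s$ in type $A$. There is none if $G^\vee$ is symplectic, because a product of symplectic groups has at most one cuspidal pair.

For the exceptional groups, Table \ref{t:list} lists the classes of isolated elements whose centraliser has several cuspidal pairs with the same $\beta$. In each case these pairs lie on a single unipotent class. Within each group, the order of $\omega_\rho$ distinguishes the classes.

\begin{table}[h]
\caption{Multiple classes in the exceptional groups\label{t:list}}
\begin{tabular}{|c|l|l|}
\hline
$G^\vee$ & $Z_{G^\vee}(s)$ & order of $\omega_\rho$\\
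\hline\hline
$G_2$ & $A_2$ & $3$\\ \hline
$F_4$ & $2A_2$,\ \ $A_3+A_1$ & $3,\ 4$\\ \hline
$E_6$ & $3A_2$ & $3$\\ \hline
$E_7$ & $A_5+A_2$,\ \ $A_5+A_2$,\ \ $2A_3+A_1$ & $3,\ 6,\ 4$\\ \hline
$E_8$ & $E_6+A_2$,\ \ $D_5+A_3$,\ \ $2A_4$,\ \ $A_5+A_2+A_1$ & $3,\ 4,\ 5,\ 6$\\ \hline
\end{tabular}
\end{table}

In a spin group, a noncentral isolated $s$ acts on the vector representation with eigenvalues $1$ and $-1$, of multiplicities $m,m'>0$. Its class is determined by $m$, and its centraliser is $(\Spin_m\times\Spin_{m'})/\mu_2$. If $\beta(-1)=1$, there is at most one cuspidal pair. If $\beta(-1)=-1$, cuspidal pairs exist only for $m=k(k+1)/2$ and $m'=k'(k'+1)/2$, and their Jordan types are those in the statement. Thus $u$ determines the set $\{k,k'\}$, and (b) follows.
\end{proof}

\section{Jacquet modules and transfer}

\subsection{Elliptic characters}
Put $\CR(G)=\bigoplus_\beta R(G_\beta)$, where $R$ denotes the complexified Grothendieck group of representations of finite length. A \emph{constituent} of a virtual representation is an irreducible representation with nonzero coefficient. The pure inner twists of a Levi subgroup $M$ inject into those of $G$, with image the twists that have a parabolic subgroup of type $M$. So we have normalised induction and Jacquet restriction maps $i_M$ and $r_M$ between $\CR(M)$ and $\CR(G)$. The \emph{exponents} of $\pi$ are the constituents of $r_T\pi$.

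For a semisimple group, the elliptic pairing $\<\ ,\ \>$ of characters is positive semidefinite and equals the Euler--Poincar\'e pairing. Its radical is spanned by the properly induced representations \cite{Kaz,SS}. Representations with different cuspidal supports are orthogonal. A square-integrable representation has norm one and is orthogonal to every other irreducible tempered representation. On $\CR(G)$ we take the sum of the pairings.

Arthur's elliptic tempered characters \cite{Ar1} span a complement $D_\el$ of the radical. It consists of the virtual representations whose Jacquet modules, computed in the Grothendieck group, satisfy Casselman's inequalities for square-integrability (\cite{He}, \cite[XI]{MW2}). Hence $D_\el$ is preserved by projection to any set of cuspidal supports, and it contains every virtual representation whose proper Jacquet modules vanish. For a split semisimple $H$, let $SD_\el(H)$ be the space of stable elements of $D_\el$ for $H(F)$, and put
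\[
\<S,S'\>_\st=|Z(H^\vee)|\,\<S,S'\>.
\]

\subsection{Hecke algebras}
Let $\tau$ be a unitary supercuspidal representation of a Levi subgroup $L_\beta(F)$, and put $\tau_\nu=\tau\otimes\chi_{e^\nu}$ for $\nu\in\fa_L$. Let $W_\tau$ be the stabiliser of $\tau$ in the relative Weyl group. A reflection $s_\alpha$ in the relative Weyl group determines a Levi subgroup $M_\alpha$ in which $L$ is maximal. By \cite{Si}, there is at most one $k>0$ such that $i_L^{M_\alpha}\tau_\nu$ is reducible for $\alpha(\nu)=k$. We call it the \emph{reducibility point} of $\tau$ at $\alpha$.

\begin{theorem}[{\cite[Theorem B]{So}}]\label{t:sol}
Suppose that $W_\tau$ is generated by reflections, and that $\tau$ has a reducibility point $k_\alpha$ for every reflection $s_\alpha\in W_\tau$. Then the category of finite length representations of $G_\beta(F)$ with cuspidal supports among the $(L_\beta,\tau_\nu)$ is equivalent to the category of modules of the graded Hecke algebra of $(\fa_L,W_\tau,k_\alpha)$. The multiplicity of $\tau_\nu$ in $r_L$ corresponds to the multiplicity of the weight $\nu$.
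\end{theorem}

The hypotheses ensure that the $R$-group and the cocycle of \cite{So} are trivial. The equivalence preserves Euler--Poincar\'e pairings, since on both sides Ext groups may be computed in the category of objects of finite length. Thus, if $G$ is adjoint and a representation $E$ corresponds to $E(\varphi,\rho)$, then
\begin{equation}\label{e:lower}
\<E,E\>\ge(\rho,\rho)_\el.
\end{equation}
Indeed, equality holds for tempered $\varphi$, and the right side is zero otherwise.

For $L=T$ and a principal pair, we obtain the Kazhdan--Lusztig standard module $I(\varphi,\rho)$ of $G(F)$. It is irreducible and tempered if $\varphi$ is tempered, and square-integrable if $\varphi$ is also discrete \cite{KL}. We put $I(\varphi,\rho)=0$ for the other pairs. Identifying $t$ with $\chi_t$, we have $r_TI(\varphi,\rho)=r_T[\varphi,\rho]$. By Theorem \ref{t:weights}(a),
\begin{equation}\label{e:iw}
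\text{the Iwahori-spherical part of $\pi\in R(G)$ is determined by the unramified part of $r_T\pi$.}
\end{equation}

\subsection{Transfer}\label{s:transfer}
Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. Consider the pairs $(b,\gamma)\in G(\breve F)^2$ with $\gamma$ strongly regular semisimple and $b\sigma(\gamma)b^{-1}=\gamma$. The group $G(\breve F)$ acts on them by $g(b,\gamma)=(gb\sigma(g)^{-1},g\gamma g^{-1})$. Each orbit contains a pair $(b_0,\gamma_0)$ with $\gamma_0\in G(F)$, and then $b_0$ lies in the torus $T_0=Z_G(\gamma_0)$.

Let $h\in G^\vee$ be semisimple and let $H$ be the split group dual to $Z_{G^\vee}(h)$. An element $\gamma_H\in H(F)$ related to $\gamma_0$ makes $h$ a Galois invariant element of $T_0^\vee$. So $h$ pairs with the Kottwitz invariant of $b_0$, giving a number $\<b_0,h\>$. Let $\Delta_0$ be the Whittaker normalised transfer factor of $(H,G)$ without the term $\Delta_{IV}$. We take the sign convention for which
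\begin{equation}\label{e:factor}
\Delta(\gamma_H;b,\gamma)=\Delta_0(\gamma_H,\gamma_0)\<b_0,h\>
\end{equation}
does not depend on $(b_0,\gamma_0)$. For a stable virtual character $S$ of $H(F)$, put
\begin{equation}\label{e:Theta}
\Theta_{h,S}(b,\gamma)=|D_G(\gamma)|^{-1/2}\sum_{\gamma_H}\Delta(\gamma_H;b,\gamma)\,|D_H(\gamma_H)|^{1/2}S(\gamma_H).
\end{equation}
The sum is over stable classes, and $D_G,D_H$ are the Weyl discriminants. If $b$ represents the pure inner twist $\beta$, then $\gamma$ ranges over $G_\beta(F)$ and \eqref{e:factor} is the usual transfer factor, as in \cite{Ka}. Let $e(G_\beta)$ be the Kottwitz sign.

\begin{theorem}[Arthur \cite{Ar2}, Hiraga \cite{Hi}]\label{t:transfer}
There is an element $\Tr_hS\in\CR(G)$ whose character on $G_\beta(F)$ is $e(G_\beta)\Theta_{h,S}(b,\cdot)$. It has the following properties.
\begin{enumerate}
\item[(a)] Transfer commutes with parabolic induction from Levi subgroups $M$ with $h\in M^\vee$.
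\item[(b)] Let $Q$ run over the $H^\vee$-orbits of conjugates of $P^\vee$ that contain $h$, and let $r_Q$ be the Jacquet functor of $H$ dual to $Q\cap H^\vee$. Then $r_QS$ is stable, and $r_M\Tr_hS=\sum_Q\Tr_{h_Q}r_QS$.
\item[(c)] If $G$ is adjoint, then $D_\el\subset\CR(G)$ is the orthogonal sum of the spaces $\Tr_hSD_\el(H)$ over the classes of isolated $h$, and $\<\Tr_hS,\Tr_hS'\>=\<S,S'\>_\st$.
\end{enumerate}
\end{theorem}

These results are unconditional now that the fundamental lemma is known. No constants appear in (a) and (b), because the factors \eqref{e:factor} restrict to those of a Levi subgroup; in particular $\Delta_0=1$ on $T$. The formula in (c) follows from the Weyl integration formula and the orthogonality of the characters of $H^1(F,T_0)$. It has no automorphism factor, because we sum over all $\beta$ and $Z_{G^\vee}(h)$ is connected.

By \eqref{e:Theta}, we have $\Tr_{zh}=\beta(z)\Tr_h$ on $G_\beta$ for central $z$. Transfer is also compatible with isomorphisms, with products, with inflation from $G_{\ad}$, and with twisting by the characters $\chi_z$. We call a construction \emph{natural} if it has these four compatibilities. The centre of $G$ is a split torus, so $G_\beta(F)$ surjects onto the points of its adjoint group, and naturality reduces questions about $G$ to $G_{\ad}$.

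\section{The virtual characters}\label{s:virtual}

\begin{proposition}\label{p:virtual}
There are natural stable virtual representations $S_H(\varphi)$ of $H(F)$, for all split $H$ and all parameters $\varphi$, and natural linear maps $\iota:\CK(G)\to\CR(G)$, with the following properties.
\begin{enumerate}
\item[(a)] $S_H(\varphi)=i_MS_M(\varphi)$ if $\varphi$ lies in $M^\vee$, and $r_MS_H(\varphi)=\int_{X_M(\varphi)}S_M(\varphi_Q)$ for all $M$.
\item[(b)] $\iota\{\varphi,h\}=\Tr_hS_H(\varphi)$, where $H^\vee=Z_{G^\vee}(h)$, and $r_M\iota=\iota r_M$.
\item[(c)] $\iota[\varphi,\rho]=I(\varphi,\rho)$ if $(\varphi,\rho)$ is principal.
\item[(d)] Let $H$ be semisimple. The $S_H(\varphi)$ with $\varphi$ discrete are orthogonal elements of $SD_\el(H)$, with $\<S_H(\varphi),S_H(\varphi)\>_\st=|A_\varphi|$. An element of $SD_\el(H)$ orthogonal to all of them has no unramified exponent.
\end{enumerate}
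\end{proposition}

\begin{proof}
For a torus take $S_T(t)=\chi_t$. We use induction on the dimension of the adjoint quotient. In Steps 1--4, $G$ is adjoint and $Z=Z(G^\vee)$. Each step of the construction is natural.

\smallskip\noindent\emph{Step 1: the terms given by induction.}
If $\varphi$ is not discrete, let $M^\vee$ be the centraliser of a maximal torus of $Z(\varphi)$, and put $S_G(\varphi)=i_MS_M(\varphi)$. This is stable, and the first part of (a) follows from the conjugacy of maximal tori. Now
\[
\Pi(\varphi,h)=\Tr_hS_H(\varphi)
\]
is defined unless $\varphi$ is discrete and $h\in Z$. If $\varphi$ and $h$ lie in a proper Levi subgroup $M^\vee$, Theorem \ref{t:transfer}(a) gives
\begin{equation}\label{e:ind}
\Pi(\varphi,h)=i_M\,\iota\{\varphi,h\}.
\end{equation}
Take for $M^\vee$ the centraliser of a maximal torus $D\ne1$ of $Z(\varphi,h)^0$. We get $\Pi(\varphi,th)=\Pi(\varphi,h)$ for $t\in D$, so $\Pi(\varphi,h)$ depends only on the class of $h$ in $A_\varphi$. We may therefore always take $h\notin Z$. Theorem \ref{t:transfer}(b) and property (a) for $H$ then give
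\begin{equation}\label{e:jac}
r_M\Pi(\varphi,h)=\iota\, r_M\{\varphi,h\}\qquad(M\neq G).
\end{equation}
By \eqref{e:iw}, the Iwahori-spherical part of $\Pi(\varphi,h)$ on $G(F)$ is $\sum_\rho\tr\rho(h)I(\varphi,\rho)$. Finally, \eqref{e:ind}, Theorem \ref{t:transfer}(c) and property (d) for $H$ give
\begin{equation}\label{e:orth}
\<\Pi(\varphi,h),\Pi(\varphi',h')\>=
\begin{cases}
|Z_{\Gamma_u}(s,h)|&\text{if $(\varphi,h)$ is conjugate to $(\varphi',h')$ and $(s,h)$ is elliptic,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\smallskip\noindent\emph{Step 2: discrete parameters.}
Let $\varphi$ be discrete and $A=A_\varphi$. Define $S_G(\varphi)$ by
\begin{equation}\label{e:defS}
|Z|\,S_G(\varphi)=|A|\,I(\varphi,\one)-\sum_{h\in A\setminus Z}\Pi(\varphi,h).
\end{equation}
This lies in $D_\el$. It lives on the split form, because $A\setminus Z$ is stable under $Z$.

We claim that it is orthogonal to $\Tr_{h'}S'$ for every noncentral isolated $h'$ and every $S'\in SD_\el(H')$. Suppose first that $S'=S_{H'}(\varphi')$ with $\varphi'$ discrete. The pairing of $I(\varphi,\one)$ with $\Pi(\varphi',h')$ is $1$ if $\varphi'$ is conjugate to $\varphi$ in $G^\vee$, and $0$ if not. By \eqref{e:orth}, the pairing of the sum in \eqref{e:defS} with $\Pi(\varphi',h')$ is $|A|$ and $0$ in these two cases. Suppose next that $S'$ is orthogonal to all such $S_{H'}(\varphi')$. Then $\Tr_{h'}S'$ is orthogonal to the sum. It has no unramified exponent, by (d) for $H'$ and Theorem \ref{t:transfer}(b), so it is also orthogonal to $I(\varphi,\one)$. The claim follows, and $S_G(\varphi)$ is stable by Theorem \ref{t:transfer}(c).

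Let $M\ne G$. By \eqref{e:support} and (c) for $M$, the element $\iota\,r_M[\varphi,\one]$ is Iwahori-spherical. By \eqref{e:iw} it equals $r_MI(\varphi,\one)$. Applying $r_M$ to \eqref{e:defS}, we obtain
\[
r_MS_G(\varphi)=|Z|^{-1}\sum_{z\in Z}\iota\,r_M\{\varphi,z\}=\int_{X_M(\varphi)}S_M(\varphi_Q).
\]
For nondiscrete $\varphi$, this formula is the split component of \eqref{e:jac} with $h=1$. So (a) holds. Put $\Pi(\varphi,z)=\Tr_zS_G(\varphi)$ for $z\in Z$, and $\iota\{\varphi,h\}=\Pi(\varphi,h)$ in all cases. Theorem \ref{t:transfer}(b) extends \eqref{e:jac} to central $h$, so (b) holds.

For discrete $\varphi$ we now have $\sum_{h\in A}\Pi(\varphi,h)=|A|I(\varphi,\one)$. Pairing with $\Tr_1S$ gives
\begin{equation}\label{e:detect}
\<S,S_G(\varphi)\>_\st=|A_\varphi|\,\<S,I(\varphi,\one)\>,\qquad S\in SD_\el(G).
\end{equation}
With $S=S_G(\varphi')$, this proves the orthogonality relations in (d). Hence \eqref{e:orth} holds for all pairs.

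\smallskip\noindent\emph{Step 3: principal pairs.}
Let $(s,h)$ be elliptic. Then $Z_{\Gamma_u}(s)^0$ is a torus, $h$ has $\det_{\mathfrak t}(1-h)$ fixed points on it, and the component of $h$ is a single orbit of this torus. So $|Z_{\Gamma_u}(s,h)|=|Z_{A_\varphi}(h)|\det_{\mathfrak t}(1-h)$. For nonelliptic pairs the determinant vanishes. Thus \eqref{e:orth} gives
\begin{equation}\label{e:norm}
\<\iota[\varphi,\rho],\iota[\varphi,\rho]\>=(\rho,\rho)_\el\quad\text{for all }(\varphi,\rho).
\end{equation}
For a principal pair, write $\iota[\varphi,\rho]=I(\varphi,\rho)+Y$. As in Step 2, $r_MY=0$ for all $M\ne G$. So $Y$ lies in $D_\el$, and it is orthogonal to $I(\varphi,\rho)$ by \eqref{e:iw}. Now \eqref{e:lower} and \eqref{e:norm} give $\<Y,Y\>=0$. Hence $Y=0$, which proves (c).

\smallskip\noindent\emph{Step 4: the end of (d).}
Let $S\in SD_\el(G)$ be orthogonal to all discrete $S_G(\varphi)$. Then $\Tr_1S$ is orthogonal to the image of $\iota$, which contains all Iwahori-spherical representations of $G(F)$. So the Iwahori-spherical part of $S$ is an element of $D_\el$ of norm zero, and it vanishes.

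\smallskip\noindent\emph{Step 5: other groups.}
Let $H$ have adjoint quotient $G$. Put $S_H(z\pr^\vee\varphi)=\chi_z\otimes\pr^*S_G(\varphi)$. This is well defined, since $S_G(z\varphi)=\chi_z\otimes S_G(\varphi)$ for $z\in Z$. Property (a) is inherited from $G$. If the centre of $H$ is connected, so are the map $\iota$ and properties (b) and (c).

It remains to prove (d) for semisimple $H$. Pullback by $\pr$ preserves Casselman's inequalities, and hence $D_\el$. By Frobenius reciprocity,
\[
\<\pr^*S_G(\varphi),\pr^*S_G(\varphi')\>=\sum_\chi\<\chi\otimes S_G(\varphi),S_G(\varphi')\>,
\]
where $\chi$ runs over the characters of $G(F)/\pr H(F)$. If $\chi$ is ramified on $T(F)$, then $\chi\otimes S_G(\varphi)$ has no unramified exponent, and its term vanishes by \eqref{e:detect}. The other $\chi$ are the $\chi_z$ with $z\in\ker\pr^\vee$. So the sum is zero unless the unipotent classes agree. In that case it is
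\[
|Z|^{-1}\,\#\{(z,g)\in\ker\pr^\vee\times\Gamma_u\mid zgsg^{-1}=s'\}.
\]
Multiplying by $|Z(H^\vee)|=|Z|/|\ker\pr^\vee|$, we get the number of elements of $\pr^\vee\Gamma_u$ that conjugate $\pr^\vee s$ to $\pr^\vee s'$. These are the required orthogonality relations.

Finally, let $S\in SD_\el(H)$ be orthogonal to all discrete $S_H(\varphi)$. Projection to the trivial central character changes neither this property nor the unramified exponents, so we may view $S$ as a virtual representation of $\pr H(F)$. Its induction $S'$ to $G(F)$ lies in $SD_\el(G)$, since $\pr H(F)$ is a union of stable classes. By reciprocity $S'$ is orthogonal to all discrete $S_G(\varphi)$, so it has no unramified exponent. But $r_TS'$ is induced from the minimal Jacquet module of $S$, and every unramified character of the split maximal torus of $H$ is the pullback of an unramified character of $T(F)$. Hence $S$ has no unramified exponent.
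\end{proof}

From now on we write $\pi(\varphi,\rho)=\iota[\varphi,\rho]$ and $\Pi(u,s,h)=\iota\{\varphi,h\}$. The virtual representation $\pi(\varphi,\rho)$ lives on $G_\beta$, where $\beta$ is the character of $Z(G^\vee)$ on $\rho$. For adjoint $G$, \eqref{e:orth} shows that the $\pi(\varphi,\rho)$ with $\varphi$ discrete are orthonormal.

\section{Noncuspidal pairs}\label{s:noncusp}

\begin{theorem}\label{t:precise}
\textup{(a)} The map $(\varphi,\rho)\mapsto\pi(\varphi,\rho)$ is a bijection from the cuspidal pairs of $G$ to the supercuspidal unipotent representations of the groups $G_\beta(F)$.

\textup{(b)} Let $\fd=(L,\varphi_L,\rho_L)$ be a cuspidal datum and $\tau=\pi(\varphi_L,\rho_L)$. Then Theorem \ref{t:sol} applies to $\tau$ and gives the algebra $\bH_\fd$. If $(\varphi,\rho)$ belongs to $\fd$, then $\pi(\varphi,\rho)$ corresponds to the class of $E(\varphi,\rho)$.
\end{theorem}

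\begin{proof}[Proof of Theorem \ref{t:main}, assuming Theorem \ref{t:precise}]
An irreducible representation is unipotent exactly when its cuspidal support is. By Theorem \ref{t:lusztig}(a), the $\pi(\varphi,\rho)$ therefore form a basis of the unipotent part of $\CR(G)$, and they are irreducible for tempered $\varphi$. In that case they are tempered, since by \eqref{e:ind} each $\Pi(\varphi,h)$ is induced from an elliptic tempered character.

If $\varphi$ is not tempered, apply \eqref{e:ind} to the centraliser of the hyperbolic part of $s$. It shows that $\pi(\varphi,\rho)$ is a nontempered standard module in the sense of Langlands. Standard modules are linearly independent, so every tempered unipotent representation comes from a tempered $\varphi$. This gives \eqref{e:LLC}.

By Proposition \ref{p:virtual}(b) with $h=1$, our $S_H$ is that of Definition \ref{d:S}. So Proposition \ref{p:virtual} gives Conjecture \ref{conj}. Conversely, any family as in Theorem \ref{t:main} satisfies the recursive definitions in Steps 1, 2 and 5, which proves uniqueness.
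\end{proof}

The following lemma uses only Proposition \ref{p:virtual}, so it is available in every rank.

\begin{lemma}\label{l:red}
Let $\fd=(L,\varphi_L,\rho_L)$ be a cuspidal datum for a split group $M$ with connected centre. Assume that $L$ is maximal in $M$ and $W_\fd=\{1,s_\alpha\}$. Then every supercuspidal constituent $\tau$ of $\pi(\varphi_L,\rho_L)$ has reducibility point $k_\alpha$.
\end{lemma}

\begin{proof}
By naturality, all constituents of $\pi(\varphi_L,\rho_L)$ have unitary central character. Let $\alpha(\nu)=k_\alpha$. Then $\bH_\fd$ has a one-dimensional module of weight $\nu$. Its class $v\in\CK(M)_\fd$ satisfies $r_Lv=\fd_\nu$, by \eqref{e:support} and because $s_\alpha$ fixes $\fd$. So $r_L\iota v=\pi(\varphi_L,\rho_L)\otimes\chi_{e^\nu}$. This contains $\tau_\nu$. It does not contain $s_\alpha(\tau_\nu)$, whose central character has a different absolute value. If $i_L^M\tau_\nu$ were irreducible, these two would occur with equal multiplicity in the Jacquet module of every virtual representation.
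\end{proof}

We prove Theorem \ref{t:precise} by induction on the semisimple rank. It is clear for tori. By naturality, \emph{we assume in the rest of the paper that $G$ is simple and adjoint, and that the theorem holds for its proper Levi subgroups.}

\begin{proposition}\label{p:noncusp}
Theorem \ref{t:precise}(b) holds when $L\ne G$. If $(\varphi,\rho)$ is cuspidal, then every unipotent constituent of $\pi(\varphi,\rho)$ is supercuspidal.
\end{proposition}

\begin{proof}
Conjugation by $N_G(T)(F)$ gives isomorphisms between Levi subgroups and between their pure inner twists, and $\iota$ commutes with them. So two cuspidal data with $L\neq G$ are conjugate if and only if the corresponding pairs $(L_\beta,\tau)$ are, and $W_\tau=W_\fd$. Lemma \ref{l:red}, applied to each $M_\alpha$, shows that Theorem \ref{t:sol} applies and gives $\bH_\fd$.

Let $(\varphi,\rho)$ belong to $\fd$. Write $\pi(\varphi,\rho)=E+Y$, where $E$ is the part with cuspidal supports among the $(L_\beta,\tau_\nu)$. Since $r_L\iota=\iota r_L$, the multiplicity of $\tau_\nu$ in $r_LE$ is $m_\fd([\varphi,\rho],\nu)$. So $E$ corresponds to $E(\varphi,\rho)$, by Theorem \ref{t:weights}(a). By \eqref{e:support} and induction, $r_MY=0$ for all $M\ne G$, so $Y\in D_\el$. As $Y$ is orthogonal to $E$, \eqref{e:lower} and \eqref{e:norm} give $Y=0$.

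If $(\varphi,\rho)$ is cuspidal, all proper Jacquet modules of $\pi(\varphi,\rho)$ vanish. By Theorem \ref{t:weights}(a), its part in each of the categories just described vanishes too. These categories contain all nonsupercuspidal unipotent representations.
\end{proof}

It remains to prove Theorem \ref{t:precise}(a), which contains the case $L=G$ of (b).

\section{Shintani descent}

\subsection{Deligne--Lusztig varieties}
Let $\breve I\subset G(\breve F)$ be the standard Iwahori subgroup and $\widetilde W$ the extended affine Weyl group. Identify the $\beta$ with the elements of length zero, and choose representatives $\dot\beta\in N_G(T)(F)$. Then $G_\beta(F)$ is the group of fixed points of $\Ad(\dot\beta)\sigma$.

Let $J$ be a maximal proper $\beta$-stable set of affine simple reflections, and $\breve K\supset\breve I$ the corresponding parahoric subgroup. Then $K_\beta=\breve K\cap G_\beta(F)$ is a maximal parahoric subgroup, normalised by $\dot\beta$. For each $\beta$ we keep only one $J$ from each orbit of the elements of length zero. The groups $K_\beta$ so obtained are pairwise nonconjugate.

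The flag variety $\breve K/\breve I$ has two commuting Frobenius maps, $\sigma$ and $\sigma_\beta:g\mapsto\dot\beta\sigma(g)\dot\beta^{-1}$. For a sequence $\bw=(s_1,\dots,s_r)$ in $J$, a \emph{gallery} is a sequence of flags $(B_0,\dots,B_r)$ with $B_{i-1},B_i$ in relative position $1$ or $s_i$. The galleries with $B_r=\sigma_\beta B_0$ form a smooth projective variety $X_\bw$, on which $K_\beta$ and $\sigma$ act. Let $m\in K_\beta$ act on its cohomology by $(m^{-1})^*$. For a representation $\pi$ of $G_\beta(F)$ of finite length, the operator $\sigma^*\otimes\pi(\dot\beta)$ preserves $(H^i(X_\bw)\otimes\pi)^{K_\beta}$. Put
\[
L_{\bw,n}(\pi)=e(G_\beta)\sum_i(-1)^i\tr\big((\sigma^*\otimes\pi(\dot\beta))^n,\ (H^i(X_\bw)\otimes\pi)^{K_\beta}\big).
\]
We regard $\beta$ and $J$ as part of $\bw$, and extend $L_{\bw,n}$ by zero to $\CR(G)$. It vanishes on irreducible representations that are not unipotent. Let $\Theta_\pi$ be the character of $\pi$, and write $\Av$ for an average with respect to Haar measure. The Lefschetz formula gives, for $n\ge1$,
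\begin{equation}\label{e:lef}
L_{\bw,n}(\pi)=e(G_\beta)\Av_{m\in K_\beta}\ |X_\bw^{m\sigma^n}|\ \Theta_\pi(\dot\beta^nm^{-1}).
\end{equation}

Let $F_n/F$ be unramified of degree $n$, with ring of integers $\mathfrak o_n$. Let $I_n\subset K_n$ be the $\sigma^n$-fixed points of $\breve I\subset\breve K$, and put $\Nm\delta=\delta\sigma(\delta)\cdots\sigma^{n-1}(\delta)$. By Lang's theorem, each $\delta\in K_n\dot\beta$ can be written as $k^{-1}\dot\beta\sigma(k)$ with $k\in\breve K$. Then $m=k\sigma^n(k)^{-1}$ lies in $K_\beta$, and
\begin{equation}\label{e:match}
k\,(\delta,\Nm\delta)=(\dot\beta,\dot\beta^nm^{-1}).
\end{equation}
Modulo each congruence subgroup of $\breve K$, the map $\delta\mapsto m$ is Shintani's bijection between twisted conjugacy classes, and matching classes have isomorphic stabilisers. In the limit, it therefore preserves averages of twisted class functions.

Let $\CH(q^n)$ be the Iwahori--Hecke algebra of $G(F_n)$, with $I_n$ of volume one. Put
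\[
C_\bw=(1+T_{s_1})\cdots(1+T_{s_r})T_\beta,\qquad\Phi_\bw(\delta)=\sum_{g\in K_n/I_n}C_\bw(g^{-1}\delta\sigma(g)).
\]
The function $\Phi_\bw(\delta)$ counts the $\sigma^n$-fixed galleries with $B_r=\delta\dot\beta^{-1}\sigma_\beta B_0$. Translating them by $k$ gives
\begin{equation}\label{e:count}
\Phi_\bw(\delta)=|X_\bw^{m\sigma^n}|.
\end{equation}

The next lemma and its proof are a variant of \cite[\S3]{L1}; see also \cite{DM}.

\begin{lemma}\label{l:phase}
Let $\tau$ be a supercuspidal unipotent representation of $G_\beta(F)$. There is a unique $\omega_\tau$ of absolute value one such that, for all $\bw$ and $i$, the eigenvalues of $\sigma^*\otimes\tau(\dot\beta)$ on $(H^i(X_\bw)\otimes\tau)^{K_\beta}$ lie in $\omega_\tau\mathbb R_{>0}$.
\end{lemma}

\begin{proof}
There is exactly one $J$ for which $\tau$ has nonzero invariants under the pro-unipotent radical of $K_\beta$. These invariants form an irreducible unipotent representation of $K_\beta$ \cite{L4,FOS}. So we need only consider this $J$, and we may choose $\bw'$ with $(H^*(X_{\bw'})\otimes\tau^\vee)^{K_\beta}\ne0$.

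By \eqref{e:count}, the alternating trace of $(\sigma^*)^n$ on $H^*(X_\bw\times X_{\bw'})^{K_\beta}$ is the average of $\Phi_\bw\Phi_{\bw'}$. This average is the trace of $C_\bw\otimes C_{\bw'}$ on the space of $K_n$-invariant functions on pairs of $\bF_{q^n}$-rational flags. That space has a basis indexed by $W_J$, in which the matrix entries are polynomials in $q^n$. By purity there is no cancellation between cohomological degrees. So all eigenvalues of $\sigma^*$ on $H^*(X_\bw\times X_{\bw'})^{K_\beta}$ are powers of $q$. This space contains
\[
(H^*(X_\bw)\otimes\tau)^{K_\beta}\otimes(H^*(X_{\bw'})\otimes\tau^\vee)^{K_\beta},
\]
compatibly with the Frobenius operators. Fixing one eigenvalue on the second factor proves the lemma.
\end{proof}

For $\beta=1$, the number $\omega_\tau$ is the root of unity that Lusztig attaches to the cuspidal unipotent representation contained in $\tau^\vee$.

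\subsection{Base change}
Let $h\in T^\vee$ be isolated and $S\in SD_\el(H)$. The group $H$ is also an elliptic twisted endoscopic group for $(\operatorname{Res}_{F_n/F}G,\sigma)$. Kottwitz \cite{Ko2} proved that its transfer factor, without the discriminant term, is $\Delta(\gamma_H;\delta,\Nm\delta)$ in the notation of \eqref{e:factor}. By \cite[XI]{MW2}, the twisted transfer of a stable elliptic tempered character is a linear combination of twisted characters. Together these results say:

\begin{theorem}\label{t:twisted}
The function $\Theta_n(\delta)=\Theta_{h,S}(\delta,\Nm\delta)$ is a finite linear combination of twisted characters of $\sigma$-stable irreducible representations of $G(F_n)$.
\end{theorem}

The Kazhdan--Lusztig modules vary algebraically with the parameter of the Hecke algebra \cite[\S5]{KL}. For commuting elements $t,s\in\Gamma_u$ of finite order, we thus have virtual $\CH(v^2)$-modules $I_v(u,t,s)$, whose traces are Laurent polynomials in $v$. At $v=q^{n/2}$ they give the Iwahori-fixed vectors of $\sum_\rho\tr\rho(s)I(tu,\rho)$ for the group $G(F_n)$. At $v=1$ they give virtual representations of $\widetilde W$.

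A sequence of the form $n\mapsto\sum_ac_aa^n$, with finitely many $a\in\bC^\times$, determines its coefficients $c_a$. We may therefore replace each $a$ by $a/|a|$. Applied to $L_{\bw,n}(\pi)$, this defines linear forms $L^0_{\bw,n}$ on $\CR(G)$ for all $n\in\mathbb Z$.

\begin{theorem}\label{t:shintani}
\textup{(a)} If $S\in SD_\el(H)$ has no unramified exponent, then $L^0_{\bw,n}(\Tr_hS)=0$.

\textup{(b)} For every elliptic pair $(s,h)$ in $\Gamma_u$,
\begin{align*}
L_{\bw,n}(\Pi(u,s,h))&=\tr\big(C_\bw,\ I_{q^{n/2}}(u,s^nh,s)\big)&&(n\ge1),\\
L^0_{\bw,n}(\Pi(u,s,h))&=\tr\big(C_\bw,\ I_1(u,s^nh,s)\big)&&(n\in\mathbb Z).
\end{align*}
\end{theorem}

\begin{proof}
Let $S\in SD_\el(H)$ and $n\ge1$. Since $G$ is split, $\sigma$ acts trivially on $\CH(q^n)$. So it acts by a scalar on the $I_n$-fixed vectors of a $\sigma$-stable irreducible representation. By Theorem \ref{t:twisted}, there is a virtual $\CH(q^n)$-module $V_n$ with
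\[
\tr(\phi,V_n)=\int_{G(F_n)}\phi(\delta)\Theta_n(\delta)\,d\delta.
\]
Take $\phi=C_\bw$. By \eqref{e:match}, \eqref{e:count} and \eqref{e:lef},
\begin{equation}\label{e:sh}
\tr(C_\bw,V_n)=\Av_{\delta\in K_n\dot\beta}\Phi_\bw(\delta)\Theta_n(\delta)=\Av_{m\in K_\beta}|X_\bw^{m\sigma^n}|\,\Theta_{h,S}(\dot\beta,\dot\beta^nm^{-1})=L_{\bw,n}(\Tr_hS).
\end{equation}

We compute the weights of $V_n$ with the elementary functions of \cite{La}. Let $\mu$ be a strictly dominant cocharacter. Twisted conjugation maps $I_n\times\mu(\varpi)T(\mathfrak o_n)$ onto $I_n\mu(\varpi)I_n$, and carries Haar measure to Haar measure. The volume of this double coset is $q^{n\ell(\mu)}=|D_G(\Nm\delta)|$, for any $\delta\in\mu(\varpi)T(\mathfrak o_n)$. So the trace on $V_n$ of the Bernstein element $q^{-n\ell(\mu)/2}T_\mu$ is the average of $|D_G(\Nm\delta)|^{1/2}\Theta_n(\delta)$ over these $\delta$.

In \eqref{e:Theta} we may take $(b_0,\gamma_0)=(\delta,\Nm\delta)$. The $\gamma_H$ are the elements $y(\Nm\delta)$, where $y$ runs over the Weyl group elements such that $y\mu$ is dominant for $H$. The factor \eqref{e:factor} is $(y\mu)(h)$. By Casselman's formula, $|D_H|^{1/2}S$ agrees at $\gamma_H$ with the character of $r_TS$. As $\Nm:T(\mathfrak o_n)\to T(\mathfrak o_1)$ is onto, the average kills the ramified exponents. If $\sum_tc_t\chi_t$ is the unramified part of $r_TS$, the trace is thus $\sum_{y,t}c_t\,(y\mu)(t^nh)$. Hence the weights of $V_n$ are
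\begin{equation}\label{e:wts}
\sum_{y,t}c_t\,[\,y^{-1}(t^nh)\,].
\end{equation}
In case (a) we get $V_n=0$ from \eqref{e:iw}, and the assertion follows from \eqref{e:sh}.

Now let $S=S_H(\varphi)$, where $\varphi$ corresponds to $su$. By Proposition \ref{p:virtual}(a), the sum \eqref{e:wts} is $\int_{X_T(\varphi)^h}[(\lambda^nh)_Q]$. The pair $\varphi_n=(\lambda^nh,N)$ is the parameter of $s^nhu$ over $F_n$. A Borel subgroup contains a semisimple element exactly when it contains its compact and hyperbolic parts. Therefore
\[
X_T(\varphi)^h=X_T(\varphi_n)^s,
\]
since both consist of the Borel subgroups that contain $s$, $h$, $u$ and the image of $\psi$. So the weights of $V_n$ are $r_T\{\varphi_n,s\}$, and $V_n=I_{q^{n/2}}(u,s^nh,s)$ by \eqref{e:iw}. This is the first formula in (b). Its right side is a Laurent polynomial in $q^{n/2}$ whose coefficients are periodic in $n$. Replacing $a$ by $a/|a|$ amounts to setting $q^{n/2}=1$, which gives the second formula.
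\end{proof}

\begin{remark}
At $v=1$ the $C_\bw$ span $\bC[W_J\beta]$. Let $R_w$ be the Deligne--Lusztig character of $K_\beta$ attached to $w\in W_J\beta$. The case $n=0$ of (b) reads
\begin{equation}\label{e:FT}
e(G_\beta)\,\<R_w,\Pi(u,s,h)\>_{K_\beta}=\tr\big(w,\ I_1(u,h,s)\big).
\end{equation}
This is the uniform part of the compatibility between the two Fourier transforms in \cite{Ci,ACR}. The dependence on $n$ can be seen in the tables for $u=A_4+A_1$ in $E_7$ \cite[\S6.6]{Ci}. In the notation used there, the coefficient of $\phi_{512,11}$ in $\Pi(u,\delta^n,\delta)$ is $-1,0,1,0$ for $n=0,1,2,3$. This equals $-\frac12(i^n+(-i)^n)$, the contribution of the two cuspidal unipotent characters of $E_7(q)$.
\end{remark}

\section{Cuspidal pairs}

\subsection{Separating the parameters}
We use the following results. Fargues and Scholze \cite[Chapter IX]{FS} attach a semisimple parameter to every irreducible representation, compatibly with class field theory and with parabolic induction. Each representation $V$ of $G^\vee$ gives a Hecke operator $T_V$ on $\CR(G)$, which preserves these parameters.

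View $\pi\in\CR(G)$ as a function $\Theta$ of pairs $(b_0,\gamma_0)$ with $\gamma_0$ elliptic, by taking $e(G_\beta)$ times its character on each $G_\beta$. Here $b_0$ matters only through its Kottwitz invariant, which lies in the Galois coinvariants of $X_*(T_0)$. By \cite[Theorem 6.5.2]{HKW}, the function attached to $T_V\pi$ is
\[
\sum_{\mu\in X_*(T_0)}\dim V_\mu\cdot\Theta(b_0+\mu,\gamma_0),
\]
after replacing $V$ by its dual if necessary. By \eqref{e:Theta}, it follows that $T_V\Tr_hS=\tr(h,V)\Tr_hS$ on elliptic elements.

\begin{lemma}\label{l:FS}
If $\varphi,\varphi'$ are discrete and not conjugate, then $\Pi(\varphi,1)$ and $\Pi(\varphi',1)$ have no common constituent.
\end{lemma}

\begin{proof}
As in \cite{KV}, choose a complex linear combination $V$ of representations whose character is $1$ at the identity and $0$ on the rest of $A_\varphi$. Apply $T_V$ to $|A_\varphi|I(\varphi,\one)=\sum_h\Pi(\varphi,h)$. We find that $\Pi(\varphi,1)$ agrees with $|A_\varphi|T_VI(\varphi,\one)$ on elliptic elements. Consider the part of $\Pi(\varphi,1)$ whose Fargues--Scholze parameter differs from that of $I(\varphi,\one)$. It has norm zero and lies in $D_\el$, so it vanishes. The parameter of $I(\varphi,\one)$ is that of $\chi_\lambda$, and $\lambda$ determines $\varphi$.
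\end{proof}

\subsection{Separating the Frobenius eigenvalues}
Fix a unipotent element $u$. Sums over $s$ now run over the classes in $\Gamma_u$ for which $su$ is discrete.

\begin{proposition}\label{p:omega}
There are numbers $a_s>0$ such that, for every $\omega$, the sum
\[
\sum_s\ \sum_{\substack{\rho:\ (su,\rho)\text{ cuspidal}\\ \omega_\rho=\omega}}a_s\dim\rho\cdot\pi(su,\rho)
\]
is a linear combination of supercuspidal unipotent representations $\tau$ with $\omega_\tau=\omega$.
\end{proposition}

\begin{proof}
The Euler--Poincar\'e pairing of two Kazhdan--Lusztig modules equals that of their specialisations to $\widetilde W$. The latter is computed from the traces of finitely many elements of finite order \cite{Re,OS}. Every such element is conjugate into one of our cosets $W_J\beta$. So there are $\bw_j$ and $c_j\in\bC$ with
\[
\sum_jc_j\tr\big(C_{\bw_j},I_1(u',t,s)\big)=\<\Pi(u',t,s),I(u,\one)\>
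\]
for all $u'$ and all elliptic pairs $(t,s)$ in $\Gamma_{u'}$. Put $\Lambda_n=\sum_jc_jL^0_{\bw_j,n}$. For elliptic $(s,h)$, the pair $(s^nh,s)$ is elliptic too, and Theorem \ref{t:shintani}(b) gives
\[
\Lambda_n(\Pi(u',s,h))=\<\Pi(u',s^nh,s),I(u,\one)\>=|A_u|^{-1}\sum_{g\in A_u}\<\Pi(u',s^nh,s),\Pi(u,1,g)\>.
\]
By \eqref{e:orth}, this vanishes unless $u'$ is conjugate to $u$ and $h=s^{-n}$. In that case it is a positive number independent of $n$, which we write as $a_s|A_{su}|$. Note that $(s,s^{-n})$ is elliptic exactly when $su$ is discrete.

The form $\Lambda_n$ vanishes on the orthogonal complement in $D_\el$ of the elliptic $\Pi(u',s,h)$. This follows from Theorem \ref{t:transfer}(c), Proposition \ref{p:virtual}(d) and Theorem \ref{t:shintani}(a). Hence $\Lambda_n=\<\,\cdot\,,y_n\>$ on all of $D_\el$, where
\[
y_n=\sum_sa_s\Pi(u,s,s^{-n})=\sum_s\sum_\rho a_s\,\omega_\rho^{-n}\dim\rho\cdot\pi(su,\rho).
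\]

The nonunipotent part $y_n'$ of $y_n$ lies in $D_\el$, and $\<y_n',y_n'\>=\Lambda_n(y_n')=0$. So $y_n$ is unipotent. By Proposition \ref{p:noncusp}, its supercuspidal part is then exactly the sum of the terms with $(su,\rho)$ cuspidal. By Lemma \ref{l:phase}, the coefficient of a supercuspidal unipotent $\tau$ in $y_n$ is
\[
\overline{\Lambda_n(\tau)}=\omega_\tau^{-n}\,\overline{\Lambda_0(\tau)}.
\]
The proposition follows from the linear independence of the sequences $\omega^{-n}$.
\end{proof}

\subsection{Proof of Theorems \ref{t:precise}(a) and \ref{t:frob}}
Fix $u$ and $\beta$. Put $f(s,\omega)=\dim\rho\cdot\pi(su,\rho)$ if $\rho\in\Cusp(s)$ has $\omega_\rho=\omega$, and $f(s,\omega)=0$ if there is no such $\rho$. This is well defined by Lemma \ref{l:list}(a), and the $f(s,\omega)$ are pairwise orthogonal. Put $f(s)=\sum_\omega f(s,\omega)$.

\smallskip\noindent\emph{Step 1: a bijection.}
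By Proposition \ref{p:noncusp}, $f(s)$ is obtained from the $G_\beta$-component of $\Pi(u,s,1)$ by removing the nonsupercuspidal unipotent constituents. By Lemma \ref{l:FS}, the $f(s)$ for different $(u,s,\beta)$ have no common constituent. By Proposition \ref{p:omega}, all constituents of $\sum_sa_sf(s)$ are supercuspidal and unipotent. The same therefore holds for each $f(s)$.

Let $f'(s,\omega)$ be the part of $f(s)$ formed by the $\tau$ with $\omega_\tau=\omega$. Using Proposition \ref{p:omega} again, we have
\begin{equation}\label{e:two}
\sum_\omega f'(s,\omega)=\sum_\omega f(s,\omega),\qquad\sum_sa_sf'(s,\omega)=\sum_sa_sf(s,\omega).
\end{equation}
Pairing the second identity with $f(s)$ shows that $f'(s,\omega)$ and $f(s,\omega)$ have the same norm.

As $u$ and $\beta$ vary, the nonzero $f'(s,\omega)$ are thus indexed by the cuspidal pairs, and no two of them have a common constituent. The number of cuspidal pairs equals the number of supercuspidal unipotent representations of the groups $G_\beta(F)$ \cite{L4,FOS}. It follows that
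\[
f'(s,\omega_\rho)=\varepsilon\dim\rho\cdot\tau(su,\rho),\qquad|\varepsilon|=1,
\]
where $\varepsilon$ may depend on the pair, and $(x,\rho)\mapsto\tau(x,\rho)$ is a bijection onto the supercuspidal unipotent representations. By construction $\omega_{\tau(x,\rho)}=\omega_\rho$. Both theorems will follow once we show that $f=f'$ and $\varepsilon=1$.

\smallskip\noindent\emph{Step 2: $f=f'$.}
If $s$ is not multiple, this follows from the first identity in \eqref{e:two}. So we may restrict the second identity to the multiple $s$ with $f(s,\omega)\ne0$. If there is only one such $s$, we are done. Otherwise there are two, say $s$ and $s'$, and we are in the situation of Lemma \ref{l:list}(b), with $G^\vee=\Spin_d$.

We claim that no supercuspidal $\tau$ is a constituent of both $\pi(su,\rho)$ and $\pi(s'u,\rho')$, for $\rho\in\Cusp(s)$ and $\rho'\in\Cusp(s')$. Let $M^\vee=\Spin_{d+4}$, and let $L^\vee$ be the preimage of $\mathsf{GL}_2\times\mathsf{SO}_d$. The derived group of $L^\vee$ is $\mathsf{SL}_2\times\Spin_d$, and it meets $Z(L^\vee)^0$ in the subgroup generated by $(-1,-1)$. Since $\beta(-1)=-1$, the product of the cuspidal pair of $\mathsf{SL}_2$ with $(su,\rho)$ gives a cuspidal datum $\fd$ for $M$ with Levi subgroup $L$. By naturality, its virtual representation is inflated from $\one\otimes\pi(su,\rho)$. Here $\one$ is the trivial representation of the anisotropic form of $\mathsf{PGL}_2$.

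The root space $\mathfrak c_\alpha$ is the tensor product of $\bC^2$ with the fixed space of $s$ in $\bC^d$, and $\mathfrak c_{2\alpha}$ is a line. The largest Jordan block of $\ad N_L$ on these has size $2k$. By \eqref{e:k} and Lemma \ref{l:red}, the reducibility point of $\one\otimes\tau$ is $(k+\frac12)\log q$. The same argument for $s'$ has the same root $\alpha$ and gives $(k'+\frac12)\log q$. As $k\ne k'$, the claim follows.

Let $\tau$ be the constituent of $f'(s,\omega)$. It occurs in $f(s)$, so it occurs neither in $f(s',\omega)$ nor in $f'(s',\omega)$. By \eqref{e:two}, it has the same coefficient in $f(s,\omega)$ as in $f'(s,\omega)$. These two elements of $D_\el$ have the same norm, so they are equal. The same holds for $s'$.

\smallskip\noindent\emph{Step 3: $\varepsilon=1$.}
We now know that $\pi(x,\rho)=\varepsilon\,\tau(x,\rho)$. Let $c(\pi)$ be the coefficient of the zero orbit in the local character expansion of a virtual representation $\pi$ of $G_\beta(F)$. It is the term of homogeneous degree zero in the character near $1$, on any maximal torus. For square-integrable $\pi$ we have
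\[
c(\pi)=(-1)^{\operatorname{rk}_FG_\beta}\deg(\pi)/\deg(\mathrm{St}_{G_\beta}),
\]
where $\deg$ is the formal degree \cite{Ro}.

If $h$ is not central and $T_0$ is elliptic, then $h$ defines a nontrivial character of the kernel of $H^1(F,T_0)\to H^1(F,G)$. So $\Theta_{h,S}$ sums to zero over the rational classes in each elliptic stable class of $G_\beta(F)$, and $c(\Tr_hS)=0$. For central $z$ we have $c(\Tr_zS)=\beta(z)e(G_\beta)c(S)$ on $G_\beta$. Expand $\pi(x,\rho)$ and $\pi(x,\one)=I(x,\one)$ in the $\Pi(u,s,h)$. We obtain
\[
c(\pi(x,\rho))=e(G_\beta)\dim\rho\cdot c(I(x,\one)).
\]
Since $e(G_\beta)=(-1)^{\operatorname{rk}_FG-\operatorname{rk}_FG_\beta}$, this says that
\begin{equation}\label{e:deg}
\varepsilon\,\frac{\deg\tau(x,\rho)}{\deg\mathrm{St}_{G_\beta}}=\dim\rho\cdot\frac{\deg I(x,\one)}{\deg\mathrm{St}_G}.
\end{equation}
So $\varepsilon$ is positive, and $\varepsilon=1$. This proves Theorems \ref{t:precise} and \ref{t:frob}, and with them Theorem \ref{t:main}. \qed

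\begin{remark}\label{r:compare}
The element $x$ that we attach to a supercuspidal representation agrees with that of \cite{L4,FOS} up to multiplication by $Z(G^\vee)$. Indeed, by \eqref{e:FT}, the multiplicities of the $R_w$ in $\pi(x,\rho)$ do not depend on $F$. So the formal degree of $\pi(x,\rho)$ is a rational function of $q$. By \eqref{e:deg} and \cite{Op}, it is a constant multiple of the adjoint $\gamma$-factor of $x$. By \cite{FOS}, this property characterises $x$ up to the centre. Theorem \ref{t:main} fixes the remaining choices.
\end{remark}

\end{document}
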